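\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\hh}{\widehat{h}}
\DeclareMathOperator{\ord}{ord}

\title[A Lehmer Inequality for Quadratic Polynomials]{A Lehmer Inequality for Quadratic Polynomials over Function Fields and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Canonical Heights, Dynamical Lehmer Conjecture, Function Fields, Non-archimedean Dynamics}
\subjclass[2020]{37P30, 37P20, 11G50}

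\begin{document}

\begin{abstract}
Let $K$ be a function field in one variable of characteristic $0$ and let $f\in K[z]$ be a non-isotrivial quadratic polynomial. We prove that every point of degree $d$ over $K$ which is not preperiodic for $f$ has canonical height at least $1/(8d)$. This settles the dynamical Lehmer conjecture for quadratic polynomials over such fields, with a constant which depends neither on $K$ nor on $f$. The exponent of $d$ is optimal, and the constant is optimal up to a factor of $2$. As a consequence, we bound the number of irreducible factors of $f^n(z)-a$, uniformly in $n$, by eight times the canonical height of the wandering point $a\in K$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite{Le} Lehmer asked whether an integer polynomial can have Mahler measure larger than $1$ but arbitrarily close to it. The expected negative answer says that a nonzero algebraic number of degree $d$, other than a root of unity, has height at least $C/d$, with $C>0$ absolute. Dobrowolski \cite{Do} proved this up to a power of $\log d$. The Weil height is the canonical height of the map $z\mapsto z^2$, and the \emph{dynamical Lehmer conjecture} predicts a bound of the same shape for the canonical height of any rational map of degree at least $2$. (See \cite[Conjecture 3.25]{Si}, where it is stated over number fields.) Over a function field one asks the same question for maps which are not isotrivial.

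In this paper we prove the function field form of the conjecture, in characteristic $0$, for all quadratic polynomials. One can take $C=1/8$, whatever the field and the polynomial. (See Theorem \ref{T:intro-main}.) Further, we deduce an explicit bound for the number of irreducible factors of the iterated preimage polynomials. (See Corollary \ref{C:intro-factors}.) The conjecture over number fields, and the conjecture for other maps, are not settled here.

For non-isotrivial polynomials over function fields, Benedetto \cite{Be} showed that the canonical height vanishes only at preperiodic points. Baker \cite{Ba} extended this to rational maps and showed that, over each fixed field, the nonzero heights are bounded away from $0$. Strong bounds in terms of the degree have mostly relied on extra structure. Hindry and Silverman \cite{HiSi} used the group law to obtain $C/d^2$ for non-isotrivial elliptic curves over function fields, and Denis \cite{De} carried Dobrowolski's method over to the Carlitz module. Over number fields, Habegger and Schmidt \cite{HS1} adapted Dimitrov's proof of the Schinzel--Zassenhaus conjecture \cite{Di} to obtain $C/d^2$ for certain postcritically finite unicritical polynomials (see also \cite{HS2}), and Mello \cite{Me} gave bounds of Dobrowolski type for polynomials of Frobenius type. We know of no earlier proof of the conjectured bound $C/d$ for a non-isotrivial polynomial in characteristic $0$. Our argument uses neither a group law nor a Frobenius congruence.

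The rest of this introduction fixes the normalizations and states the results. Sections \ref{S:discs}--\ref{S:moments} develop the tools, and Section \ref{S:main} proves the main theorems. Two lemmas on rational functions, which can be read first, are placed in the Appendix.

\subsection{The dynamical data $(K,f)$}\label{S:data}
Throughout, $k$ is an arbitrary field of characteristic $0$ and $K$ is a finitely generated extension of $k$ of transcendence degree $1$, with algebraic closure $\overline K$. A quadratic polynomial $f\in K[z]$ is conjugate, by an affine map defined over $K$, to a unique polynomial $z^2+c$ with $c\in K$. It is \emph{non-isotrivial} if $c$ is transcendental over $k$, and we always assume this.

We write $f^n$ for the $n$--th iterate of $f$. A point $x\in\overline K$ is \emph{preperiodic} if its orbit $\{f^n(x)\}_{n\geq0}$ is finite, and \emph{wandering} otherwise.

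\subsection{The associated heights and Mahler measures}\label{S:heights}
For $x\in\overline K$ transcendental over $k$, we put
$$h_K(x):=\frac{[L:k(x)]}{[L:K]},$$
where $L$ is any finite extension of $K$ containing $x$. We put $h_K(x):=0$ if $x$ is algebraic over $k$. This is the Weil height, normalized so that $h_K(x)$ is the degree of the polar divisor of $x$ when $x\in K$. The canonical height of Call and Silverman \cite{CS} is
$$\hh_{K,f}(x):=\lim_{n\to\infty}2^{-n}h_K(f^n(x)).$$
It is invariant under affine conjugation and satisfies $\hh_{K,f}(f(x))=2\hh_{K,f}(x)$. Since $f$ is non-isotrivial, Benedetto's theorem \cite{Be} says that, for $x\in\overline K$,
\begin{equation}\label{E:benedetto}
\hh_{K,f}(x)=0\quad\text{if and only if}\quad x\text{ is preperiodic}.
\end{equation}

The basic case is $K=k(t)$ and $f=z^2+t$. We let $\K$ be an algebraic closure of $k((t^{-1}))$, and we let
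$$\deg:\K\to\Q\cup\{-\infty\}$$
be the negative of its valuation, normalized by $\deg t=1$. The residue field of $\K$ is an algebraic closure $\overline k$ of $k$.

\begin{definition}
The \emph{Green function} of $f=z^2+t$ is
$$g(z):=\lim_{n\to\infty}2^{-n}\max\{0,\deg f^n(z)\},\qquad z\in\K.$$
If $P\in k[t][z]$ is monic in $z$, with roots $x_1,\dots,x_d\in\K$ listed with multiplicity, its \emph{dynamical Mahler measure} is
$$m(P):=g(x_1)+\dots+g(x_d).$$
\end{definition}

If $P$ is irreducible, then $m(P)=d\cdot\hh_{k(t),f}(x_1)$. (See Lemma \ref{L:height}.)

\subsection{The Lehmer inequality and applications}
The core of the paper is the following gap theorem. (See \S\ref{S:main-gap} for the proof.)

\begin{theorem}[the gap for Mahler measures]\label{T:intro-gap}
If $P\in k[t][z]$ is monic in $z$, then either $m(P)=0$ or $m(P)\geq 1/8$.
\end{theorem}

It implies our main result. (See \S\ref{S:main-lehmer} for the proof.)

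\begin{theorem}[the Lehmer inequality]\label{T:intro-main}
Let $(K,f)$ be as in \S\ref{S:data}. Every wandering point $x\in\overline K$ satisfies
$$\hh_{K,f}(x)\geq\frac{1}{8\,[K(x):K]}.$$
\end{theorem}

\begin{remark}
In particular, a wandering $K$--rational point has canonical height at least $1/8$, regardless of the genus or gonality of $K$. For $z^2+t$ over $k(t)$ there are wandering points of arbitrarily large degree $d$ and of height at most $1/(4d)$. (See Proposition \ref{P:sharp}.) So the exponent is optimal, and the best constant lies between $1/8$ and $1/4$.
\end{remark}

We also obtain an explicit form, for quadratic polynomials, of the eventual stability property studied by Jones and Levy \cite{JL}. (See \S\ref{S:main-applications} for the proof.)

\begin{corollary}\label{C:intro-factors}
Let $a\in K$ be wandering. For every $n\geq1$, the polynomial $f^n(z)-a$ has at most $8\,\hh_{K,f}(a)$ irreducible factors in $K[z]$, counted with multiplicity.
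\end{corollary}

\subsection{The method and its antecedents}
Suppose that $m(P)$ is small. We expand the logarithmic derivative of $P(z)/P(-z)$ at $z=\infty$ and look at its first nonzero term. The coefficient of that term lies in $k[t]$, so its degree is at least $0$. On the other hand, its degree is bounded above by following an integer--valued flow down the binary tree of discs which surround the Julia set. In characteristic $0$, this flow loses essentially nothing at the branch points, and an odd amount cannot be split evenly. The two bounds are compatible only if the term is a \emph{constant} multiple of $z^{-2^j}$, for some $j$. Such a term can be cancelled using the periodic points of period dividing $j$, which cost no height. Hence the process never stops, and this is absurd unless $P(-z)=\pm P(z)$. In that case we divide the degree by $2$ and start again.

Several ingredients have precedents. Smyth \cite{Sm} bounded the Mahler measure of a non-reciprocal polynomial through the first coefficients of its quotient by its reciprocal. Descent along even polynomials is familiar from the classical problem and appears, for example, in \cite{Di}. The function $\lambda$ of \S\ref{S:depth} is the negative logarithm of Temkin's K\"ahler seminorm \cite{Te} of a differential form, and reductions of forms and their residues are studied in \cite{TT}. Proposition \ref{P:A} is an inequality of Poisson--Jensen type on the Berkovich line (compare \cite{BR}). We prove everything we need directly, except for \eqref{E:benedetto}, which serves only to identify the points of positive height with the wandering points.

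\section{The tree of discs and the Green function}\label{S:discs}

From here until the end of \S\ref{S:main-gap}, we take $f(z)=z^2+t$.

\subsection{Discs of level $l$}
For $a\in\K$ and $s\in\Q$, the \emph{disc} of center $a$ and (logarithmic) radius $s$ is
$$B(a,s):=\{z\in\K : \deg(z-a)\leq s\}.$$
It is the disjoint union of its \emph{residue classes} $\{z:\deg(z-b)<s\}$, with $b\in B(a,s)$.

Fix $\alpha\in\K$ with $\alpha^2=-t$, so that $f(z)=(z-\alpha)(z+\alpha)$, and put
$$\Delta_0:=B(0,1/2),\qquad \Delta_+:=B(\alpha,0),\qquad\Delta_-:=B(-\alpha,0).$$
If $z\notin\Delta_0$, then $\deg f(z)=2\deg z$. Hence the limit defining $g$ exists, $g(z)=\deg z$ outside $\Delta_0$, and $g(z)=0$ exactly when the orbit of $z$ stays in $\Delta_0$. Clearly
$$g(f(z))=2g(z),\qquad g(-z)=g(z).$$

\begin{lemma}\label{L:tree}
For $l\geq0$, the set $f^{-l}(\Delta_0)$ is a disjoint union of $2^l$ discs of radius $s_l:=(1-l)/2$, called the discs of level $l$. If $\Delta$ is one of them, the following hold.
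\begin{enumerate}
\item The map $f^l:\Delta\to\Delta_0$ is bijective, and $\deg(f^l(z)-f^l(w))=\deg(z-w)+l/2$ for $z,w\in\Delta$.
\item $\Delta$ contains exactly two discs of level $l+1$, and they lie in different residue classes of $\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\deg(2\alpha)=1/2$, at least one of $z-\alpha$ and $z+\alpha$ has degree $\geq1/2$. It follows that $f^{-1}(\Delta_0)=\Delta_+\cup\Delta_-$. These two discs lie in different residue classes of $\Delta_0$. Every point of $\Delta_0$ has two opposite preimages, one in each of them. If $z,w$ lie in the same one, then
$$\deg(f(z)-f(w))=\deg(z-w)+\deg(z+w)=\deg(z-w)+1/2.$$
The Lemma follows by induction on $l$, the discs of level $l+1$ in $\Delta$ being the preimages of $\Delta_\pm$ under $f^l:\Delta\to\Delta_0$.
\end{proof}

The two discs in (2) will be called the \emph{children} of $\Delta$.

\begin{lemma}\label{L:green}
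Let $\Delta$ be a disc of level $l$, with children $\Delta_1,\Delta_2$. Let $D_i$ be the residue class of $\Delta$ containing $\Delta_i$, and let $a_i\in\Delta_i$.
\begin{enumerate}
\item If $x\in\Delta\setminus(D_1\cup D_2)$, then $2^{l+1}g(x)=1$.
\item If $x\in D_i\setminus\Delta_i$, write $\deg(x-a_i)=s_{l+1}+\delta_x$, so that $0<\delta_x<1/2$. Then $2^{l+1}g(x)=1/2+\delta_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{L:tree}(1) we may apply $f^l$ and assume that $l=0$. Then $\deg f(x)=\deg(x-\alpha)+\deg(x+\alpha)$ equals $1$ in the first case and $1/2+\delta_x$ in the second. In both cases $f(x)\notin\Delta_0$, so $2g(x)=\deg f(x)$.
\end{proof}

\subsection{The local decomposition of the height}

\begin{lemma}\label{L:height}
Let $x$ be algebraic of degree $d$ over $k(t)$, with monic minimal polynomial $P$. If $P\in k[t][z]$, then $d\cdot\hh_{k(t),f}(x)=m(P)$. Otherwise, $d\cdot\hh_{k(t),f}(x)\geq1$.
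\end{lemma}

\begin{proof}
We have
$$d\cdot h_{k(t)}(f^n(x))=\sum_v[k(v):k]\sum_y\max\{0,-\ord_v f^n(y)\},$$
where $v$ runs over the places of $k(t)/k$, $k(v)$ is the residue field, and $y$ runs over the roots of $P$ in an algebraic closure of the completion at $v$. Divide by $2^n$ and let $n\to\infty$. The infinite place contributes $\sum_y g(y)\geq0$. At a finite place, $t$ is integral, so $\max\{0,-\ord_vf^n(y)\}=2^n\max\{0,-\ord_v y\}$. By Gauss's lemma, $\sum_y\max\{0,-\ord_vy\}$ is the largest order of a pole at $v$ of a coefficient of $P$. So the finite places contribute $0$ if $P\in k[t][z]$, and a positive integer otherwise.
\end{proof}

\section{Cauchy transforms along the tree}\label{S:cauchy}

By a \emph{measure} we mean a function $\nu:\K\to k$ with finite support. It matters that its values are constants. In this section we fix a nonzero measure $\nu$, with support $S$, and study its Cauchy transform
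$$R(z):=\sum_{x\in S}\frac{\nu(x)}{z-x}=\gamma\prod_{b\in\K}(z-b)^{\ord_bR},\qquad\gamma\in\K^\times.$$
The poles of $R$ are simple, and they are the points of $S$. For a real number $r$ we write $r^+:=\max\{r,0\}$.

\subsection{Flux and depth}\label{S:depth}

\begin{definition}
The \emph{flux} into a subset $D\subseteq\K$ is the integer
$$n(D):=-1-\sum_{b\in D}\ord_bR.$$
The \emph{depth} of a disc $B=B(a,s)$ is
$$\lambda(B):=-s-\deg\gamma-\sum_{b\in\K}(\ord_bR)\max\{s,\deg(a-b)\}.$$
\end{definition}

The depth does not depend on the center $a$. Since the poles of $R$ are simple,
\begin{equation}\label{E:flux}
n(D)\leq\#(S\cap D)-1,\qquad n(D')\geq n(D)-\#\big(S\cap(D\setminus D')\big)\quad\text{for }D'\subseteq D.
\end{equation}
The formulas for $B(a,s)$ and its depth make sense for real $s$. The depth is continuous and piecewise linear in $s$, with right derivative $n(B(a,s))$. Therefore
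\begin{equation}\label{E:integral}
\lambda(B(a,s'))-\lambda(B(a,s))=\int_s^{s'}n(B(a,r))\,dr,\qquad s\leq s'.
\end{equation}

The next Lemma describes how the flux into a disc is shared among its residue classes.

\begin{lemma}\label{L:dichotomy}
Every disc $B$ has $\lambda(B)\geq0$. If $n(B)\geq1$, then the following hold.
\begin{enumerate}
\item If $\lambda(B)=0$, then at least $n(B)+1$ residue classes of $B$ meet $S$.
\item If $\lambda(B)>0$, then $\sum_Dn(D)^+\geq n(B)$, where $D$ runs over the residue classes of $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B=B(a,s)$, choose $\pi\in\K$ of degree $s$, and put $u_b:=(b-a)/\pi$ for $b\in\K$. The map $b\mapsto\overline{u_b}$ identifies the set of residue classes of $B$ with $\overline k$. Consider
$$\Theta(u):=\pi R(a+\pi u)=\sum_{x\in S}\frac{\nu(x)}{u-u_x}.$$
The factorization of $R$ shows that the Gauss degree of $\Theta$ (see \S\ref{S:gauss}) is $\|\Theta\|=-\lambda(B)$. So $\lambda(B)\geq0$ by Lemma \ref{L:exact}. Choose $\beta\in\K$ of degree $\lambda(B)$, with $\beta=1$ if $\lambda(B)=0$. The same factorization shows that the reduction $F$ of $\beta\Theta$ is a nonzero constant times
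$$\prod_{b\in B}(u-\overline{u_b})^{\ord_bR}.$$
Thus $F$ has order $n(B)+1$ at $u=\infty$, and order $-(n(D)+1)$ at the point corresponding to a residue class $D$.

If $\lambda(B)=0$, Lemma \ref{L:exact}(1) says that the poles of $F$ are simple and correspond to classes meeting $S$. As $F$ has a zero of order $n(B)+1$, it has at least that many poles. If $\lambda(B)>0$, then $F$ is a derivative by Lemma \ref{L:exact}(2), and Lemma \ref{L:primitive} gives the inequality.
\end{proof}

\subsection{A lower bound for the depth}

\begin{definition}
The \emph{escaping mass} of a disc $\Delta$ of level $l$ is
$$e(\Delta):=2^{l+1}\sum_{x\in S\cap\Delta}g(x).$$
\end{definition}

Note that $e(\Delta)$ depends only on $S$, not on the values of $\nu$. With the notation of Lemma \ref{L:green}, let
$$S_i:=S\cap(D_i\setminus\Delta_i)\quad(i=1,2),\qquad q:=\#\big(S\cap(\Delta\setminus(D_1\cup D_2))\big).$$
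That Lemma gives
\begin{equation}\label{E:mass}
e(\Delta)=q+\frac12\sum_{i=1}^2\Big(e(\Delta_i)+\sum_{x\in S_i}(1+2\delta_x)\Big).
\end{equation}
For $0\leq\delta<1/2$, the disc $B(a_i,s_{l+1}+\delta)$ lies in $D_i$, and by \eqref{E:flux} its flux is at least $n(D_i)-\#\{x\in S_i:\delta_x>\delta\}$. Taking $\delta=0$, and then integrating over $\delta$ by \eqref{E:integral}, we obtain
\begin{equation}\label{E:edge}
n(\Delta_i)\geq n(D_i)-\#S_i,\qquad 2\lambda(\Delta)\geq2\lambda(\Delta_i)+n(D_i)-2\sum_{x\in S_i}\delta_x.
\end{equation}

\begin{proposition}\label{P:A}
Every disc $\Delta$ of any level satisfies
$$2\lambda(\Delta)\geq n(\Delta)-1-e(\Delta).$$
\end{proposition}

\begin{proof}
This is clear if $n(\Delta)\leq1$, because $\lambda(\Delta)\geq0$. In particular, it holds for all discs of sufficiently large level, since these contain at most one point of $S$. We use descending induction on the level, and assume that $n(\Delta)\geq2$.

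If $\lambda(\Delta)=0$, then Lemma \ref{L:dichotomy}(1) gives $n(\Delta)+1\leq2+q\leq2+e(\Delta)$, as required.

Assume that $\lambda(\Delta)>0$. The induction hypothesis for $\Delta_i$, combined with \eqref{E:edge}, gives
$$2\lambda(\Delta)\geq2n(D_i)^+-1-e(\Delta_i)-\sum_{x\in S_i}(1+2\delta_x)$$
when $n(D_i)\geq0$. When $n(D_i)<0$ the same inequality holds because its right side is negative. Averaging over $i=1,2$ and using \eqref{E:mass}, we get
$$2\lambda(\Delta)\geq n(D_1)^++n(D_2)^++q-1-e(\Delta).$$
By \eqref{E:flux}, the sum of $n(D)^+$ over the residue classes $D\neq D_1,D_2$ is at most $q$. So Lemma \ref{L:dichotomy}(2) gives $n(D_1)^++n(D_2)^++q\geq n(\Delta)$, which completes the induction.
\end{proof}

\subsection{The gain from uneven splitting}
An integer which is not a power of $2$ cannot be halved repeatedly down to $1$. This improves the previous bound when the escaping mass is small. (We count $1$ as a power of $2$.)

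\begin{proposition}\label{P:B}
Let $\Delta$ be a disc of any level with $e(\Delta)<1/2$. Let $r$ be a positive integer which is not a power of $2$, and assume that $n(\Delta)\geq r$. Then
$$2\lambda(\Delta)\geq r-2e(\Delta).$$
\end{proposition}

\begin{proof}
We use strong induction on $r$. Since $e(\Delta)<1/2$, equality \eqref{E:mass} forces $q=0$ and $S_1=S_2=\emptyset$. Hence \eqref{E:mass} and \eqref{E:edge} become
\begin{equation}\label{E:clean}
e(\Delta_1)+e(\Delta_2)=2e(\Delta),\qquad n(\Delta_i)\geq n(D_i),\qquad2\lambda(\Delta)\geq2\lambda(\Delta_i)+n(D_i).
\end{equation}
At most two residue classes of $\Delta$ meet $S$, whereas $n(\Delta)\geq r\geq3$. By Lemma \ref{L:dichotomy}, we have $\lambda(\Delta)>0$ and
$$n(D_1)^++n(D_2)^+\geq r.$$

Suppose that $2n(D_i)\geq r+1$ for some $i$. Then \eqref{E:clean} and Proposition \ref{P:A} give
$$2\lambda(\Delta)\geq2n(D_i)-1-e(\Delta_i)\geq r-2e(\Delta).$$

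Otherwise $n(D_1)=n(D_2)=r/2$. So $r/2$ is a positive integer, and it is not a power of $2$. Choose $i$ with $e(\Delta_i)\leq e(\Delta)$. The induction hypothesis applies to $\Delta_i$ and $r/2$, and \eqref{E:clean} gives
$$2\lambda(\Delta)\geq\frac r2-2e(\Delta_i)+\frac r2\geq r-2e(\Delta).$$
\end{proof}

\section{The first nonzero moment of an odd measure}\label{S:moments}

\subsection{Odd integral measures}
The \emph{moments} of a measure $\nu$ are $p_j(\nu):=\sum_x\nu(x)x^j$, for $j\geq0$. The expansion of its Cauchy transform at infinity is
$$R(z)=\sum_{j\geq0}p_j(\nu)z^{-j-1}.$$

\begin{definition}
A measure $\nu$ is \emph{odd} if $\nu(-x)=-\nu(x)$ for all $x$, and \emph{integral} if $p_j(\nu)\in k[t]$ for all $j$. If $\nu\neq0$, its \emph{order} is the least $N$ with $p_N(\nu)\neq0$.
\end{definition}

The odd integral measures form a $k$--vector space. An odd measure has an even Cauchy transform and, if it is nonzero, an odd order. To a polynomial $P\in k[t][z]$, monic in $z$, we attach the odd measure
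$$\nu_P(x):=\ord_xP-\ord_{-x}P.$$
It is integral, because the power sums of the roots of $P$ lie in $k[t]$. Its Cauchy transform is the logarithmic derivative of $P(z)/P(-z)$.

\begin{lemma}\label{L:periodic}
For $j\geq1$, let $\mu_j:=\nu_P$ with $P=f^j(z)-z$. Then $g$ vanishes on the support of $\mu_j$. The order of $\mu_j$ is $N=2^j-1$, and $p_N(\mu_j)=2N$.
\end{lemma}

\begin{proof}
The support consists of periodic points and their negatives, so $g$ vanishes on it. Since $f^j$ is even and monic of degree $2^j$, we have
$$\frac{P(z)}{P(-z)}=\frac{f^j(z)-z}{f^j(z)+z}=1-2z^{-N}+O(z^{-N-1}).$$
The logarithmic derivative of this is $2Nz^{-N-1}+O(z^{-N-2})$.
\end{proof}

\subsection{Rigidity of the leading term}
We now show that, up to constant factors, these are the only leading terms which can occur when the sum of $g$ over the support is small.

\begin{theorem}\label{T:rigidity}
Let $\nu$ be a nonzero odd integral measure, with support $S$ and order $N$. Assume that
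$$\sum_{x\in S}g(x)<\frac14.$$
Then $N=2^j-1$ for some $j\geq1$, and $p_N(\nu)\in k^\times$.
\end{theorem}

\begin{proof}
Write $p:=p_N(\nu)$. This is a nonzero element of $k[t]$, so $\deg p$ is a nonnegative integer. By Lemma \ref{L:green}, and since $g>1/2$ outside $\Delta_0$, we have $g>1/4$ outside $\Delta_+\cup\Delta_-$. Hence $S\subseteq\Delta_+\cup\Delta_-$. As $S=-S$ and $g$ is even,
\begin{equation}\label{E:half}
e(\Delta_+)=4\sum_{x\in S\cap\Delta_+}g(x)=2\sum_{x\in S}g(x)<\frac12.
\end{equation}

In the factorization of $R$ we have $\gamma=p$ and $\sum_b\ord_bR=-N-1$. So $\lambda(B(0,s))=Ns-\deg p$ for large $s$. For every $s\geq1/2$, the disc $B(0,s)$ contains all the poles of $R$, and therefore $n(B(0,s))\geq N$. From \eqref{E:integral} we deduce
\begin{equation}\label{E:upper}
n(\Delta_0)\geq N,\qquad 2\lambda(\Delta_0)\leq N-2\deg p.
\end{equation}
If $N=1$, then $\lambda(\Delta_0)\geq0$ gives $\deg p=0$, and we are done.

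Assume that $N\geq3$, and put $r:=(N+1)/2$. Let $D_\pm$ be the residue classes of $\Delta_0$ containing $\Delta_\pm$. No other class meets $S$. So Lemma \ref{L:dichotomy} gives $\lambda(\Delta_0)>0$ and $n(D_+)^++n(D_-)^+\geq N$. Since $R$ is even, $n(D_+)=n(D_-)$. Since $N$ is odd, it follows that $n(D_+)\geq r$. Now \eqref{E:edge} gives $n(\Delta_+)\geq r$ and $2\lambda(\Delta_0)\geq2\lambda(\Delta_+)+r$. Together with \eqref{E:upper}, this yields
\begin{equation}\label{E:squeeze}
2\lambda(\Delta_+)\leq r-1-2\deg p.
\end{equation}

By Proposition \ref{P:A} and \eqref{E:half}, we have $2\lambda(\Delta_+)>r-3/2$. Hence $\deg p<1/4$, that is, $p\in k^\times$. If $r$ were not a power of $2$, Proposition \ref{P:B} and \eqref{E:half} would give $2\lambda(\Delta_+)>r-1$, contradicting \eqref{E:squeeze}. So $N+1=2r$ is a power of $2$.
\end{proof}

\section{The main theorems}\label{S:main}

We now prove the results stated in the Introduction.

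\subsection{The gap for Mahler measures}\label{S:main-gap}

\begin{proposition}\label{P:symmetric}
Let $P\in k[t][z]$ be monic in $z$ and irreducible. If $0<m(P)<1/8$, then $P(-z)=\pm P(z)$.
\end{proposition}

\begin{proof}
Suppose not. Then the irreducible polynomials $P(z)$ and $P(-z)$ have no common root, and their roots are simple. So $\nu_P$ takes the value $1$ at each root of $P$, and $-1$ at its negative. The finite set
$$E:=\{\pm x : P(x)=0,\ g(x)>0\}$$
is nonempty, and $\sum_{x\in E}g(x)=2m(P)<1/4$. In particular, $E\subseteq\Delta_0$.

Let $\mathcal N$ be the set of measures $\nu_P-\sum_jc_j\mu_j$, where the sum is finite and $c_j\in k$. Every $\nu\in\mathcal N$ is odd and integral. By Lemma \ref{L:periodic}, it agrees with $\nu_P$ on $E$, and $g$ vanishes on the rest of its support. So $\nu$ is nonzero and Theorem \ref{T:rigidity} applies to it. Thus its order is $N=2^j-1$ for some $j$, and $p_N(\nu)\in k$. By Lemma \ref{L:periodic} again,
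$$\nu-\frac{p_N(\nu)}{2N}\,\mu_j$$
belongs to $\mathcal N$ and has larger order. Consequently, $\mathcal N$ contains measures of arbitrarily large order.

Fix $x_0\in E$ and consider the polynomials
$$G_l(z):=f^l(z)\prod_{y\in E\setminus\{x_0\}}(z-y)\ \in\K[z].$$
Since $g(x_0)>0$, we can fix $l$ such that $\deg G_l(x_0)>\#E/2$. The polynomial $G_l$ vanishes on $E\setminus\{x_0\}$. If $g(x)=0$, then $x$ and $f^l(x)$ lie in $\Delta_0$, and so $\deg G_l(x)\leq\#E/2$. Therefore, for every $\nu\in\mathcal N$, the term $x=x_0$ has strictly the largest degree in the sum
$$\sum_x\nu(x)G_l(x),$$
and this sum is nonzero. But it is a $\K$--linear combination of the moments $p_i(\nu)$ with $i<2^l+\#E$. So every $\nu\in\mathcal N$ has order less than $2^l+\#E$, a contradiction.
\end{proof}

\begin{theorem}[the gap for Mahler measures]\label{T:gap}
If $P\in k[t][z]$ is monic in $z$, then either $m(P)=0$ or $m(P)\geq1/8$.
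\end{theorem}

\begin{proof}
Suppose that $0<m(P)<1/8$, and take such a $P$ of least degree in $z$. Since $m$ is nonnegative and $m(P_1P_2)=m(P_1)+m(P_2)$, the polynomial $P$ is irreducible. By Proposition \ref{P:symmetric}, it is odd or even. If it is odd, then $P=z$ and $m(P)=g(0)=1/2$, which is excluded. So $P$ is even, and $P(z)=Q(z^2+t)$ for a polynomial $Q\in k[t][z]$ which is monic and of half the degree. Each root $y$ of $Q$ accounts for two roots of $P$, counted with multiplicity, and $g$ takes the value $g(y)/2$ at both. Hence $m(Q)=m(P)$, contradicting the choice of $P$.
\end{proof}

\subsection{The Lehmer inequality}\label{S:main-lehmer}

\begin{theorem}[the Lehmer inequality]\label{T:main}
Let $(K,f)$ be as in \S\ref{S:data}. Every wandering point $x\in\overline K$ satisfies
$$\hh_{K,f}(x)\geq\frac1{8\,[K(x):K]}.$$
\end{theorem}

\begin{proof}
After an affine conjugation over $K$, we may assume that $f=z^2+t$, where $t\in K$ is transcendental over $k$. Put $K_0:=k(t)$. The extension $K/K_0$ is finite, and $h_K=[K:K_0]\,h_{K_0}$ by definition. Therefore
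$$[K(x):K]\,\hh_{K,f}(x)=[K(x):K_0]\,\hh_{K_0,f}(x)\geq[K_0(x):K_0]\,\hh_{K_0,f}(x).$$
The right side is positive by \eqref{E:benedetto}. By Lemma \ref{L:height}, it is either at least $1$, or equal to $m(P)$ for a polynomial $P\in k[t][z]$ which is monic in $z$. In the second case it is at least $1/8$, by Theorem \ref{T:gap}.
\end{proof}

\begin{proposition}\label{P:sharp}
Let $K=k(t)$ and $f=z^2+t$. There are wandering points $y\in\overline K$ of arbitrarily large degree such that $[K(y):K]\,\hh_{K,f}(y)\leq1/4$.
\end{proposition}

\begin{proof}
The polynomial $P=z^2-z+t-1$ is irreducible. Each of its roots $x\in\K$ has $\deg x=1/2$ and satisfies
$$f(x)=x+1,\qquad f^2(x)=3x+2,\qquad f^3(x)=-8t+21x+13.$$
So $g(x)=1/8$, and Lemma \ref{L:height} gives $\hh_{K,f}(x)=1/8$. If $f^n(y)=x$, then $\hh_{K,f}(y)=2^{-n-3}$ and $[K(y):K]\leq2^{n+1}$. Finally, $[K(y):K]\geq2^n$ by Theorem \ref{T:main}.
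\end{proof}

\subsection{Iterated preimages}\label{S:main-applications}

\begin{corollary}
Let $(K,f)$ be as in \S\ref{S:data} and let $a\in K$ be wandering. For every $n\geq1$, the polynomial $f^n(z)-a$ has at most $8\,\hh_{K,f}(a)$ irreducible factors in $K[z]$, counted with multiplicity.
\end{corollary}

\begin{proof}
Every root is wandering, of canonical height $2^{-n}\hh_{K,f}(a)$. By Theorem \ref{T:main}, every irreducible factor has degree at least $2^n/(8\,\hh_{K,f}(a))$. The degrees of the factors add up to $2^n$.
\end{proof}

\begin{remark}
Characteristic $0$ is used in an essential way in Lemma \ref{L:dichotomy}(2): in characteristic $p$, a rational function without residues need not be a derivative. Degree $2$ is used in Theorem \ref{T:rigidity}, where the leading terms allowed by the estimates are exactly those supplied by the periodic points. We do not know whether a statement of that kind holds in higher degree.
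\end{remark}

\section{Appendix}

Here we prove the two facts on rational functions used in Lemma \ref{L:dichotomy}.

\subsection{Reduction of sums of simple fractions}\label{S:gauss}
The \emph{Gauss degree} of a polynomial in $\K[u]$ is $\|\sum a_iu^i\|:=\max_i\deg a_i$. It extends to $\K(u)$ in such a way that $-\|\cdot\|$ is a valuation, with residue field $\overline k(u)$. If $\|\Theta\|\leq0$, we write $\overline\Theta\in\overline k(u)$ for the reduction of $\Theta$. It is nonzero exactly when $\|\Theta\|=0$.

\begin{lemma}\label{L:exact}
Let $\Theta=\sum_ic_i/(u-u_i)$ be a nonzero finite sum, with $c_i\in k$ and $u_i\in\K$. Then $\|\Theta\|\leq0$, and the following hold.
\begin{enumerate}
\item If $\|\Theta\|=0$, then the poles of $\overline\Theta$ are simple and lie among the $\overline{u_i}$ with $\deg u_i\leq0$.
\item If $\|\Theta\|<0$ and $\beta\in\K$ has degree $-\|\Theta\|$, then $\overline{\beta\Theta}$ is the derivative of an element of $\overline k(u)$.
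\end{enumerate}
\end{lemma}

\begin{proof}
We have $\|u-u_i\|=\max\{0,\deg u_i\}$. Hence $\|\Theta\|\leq0$ and
$$\overline\Theta=\sum_{\deg u_i\leq0}\frac{c_i}{u-\overline{u_i}}.$$
This proves (1).

In case (2) the displayed sum vanishes. As $k$ injects into the residue field, for every $w\in\overline k$ we get
\begin{equation}\label{E:residues}
\sum_{\deg u_i\leq0,\ \overline{u_i}=w}c_i=0.
\end{equation}
Choose a lift $v_w\in\K$ of each $w$. For $J\geq1$, we use the expansions
\begin{align*}
\frac1{u-u_i}&=\sum_{j=0}^{J-1}\frac{(u_i-v_w)^j}{(u-v_w)^{j+1}}+\frac{(u_i-v_w)^J}{(u-v_w)^J(u-u_i)}&&\text{if }\deg u_i\leq0,\ \overline{u_i}=w,\\
\frac1{u-u_i}&=-\sum_{j=0}^{J-1}\frac{u^j}{u_i^{j+1}}+\frac{u^J}{u_i^J(u-u_i)}&&\text{if }\deg u_i>0.
\end{align*}
The Gauss degrees of the remainders tend to $-\infty$ as $J\to\infty$. When we sum over $i$, the terms in $(u-v_w)^{-1}$ cancel, by \eqref{E:residues}. So, for large $J$, we have $\beta\Theta=\Theta_0+\Theta_1$, where $\|\Theta_1\|<0$ and $\Theta_0$ is a finite $\K$--linear combination of the functions
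$$u^j\quad(j\geq0),\qquad(u-v_w)^{-j}\quad(j\geq2,\ w\in\overline k).$$
These functions have Gauss degree $0$, and their reductions are linearly independent over $\overline k$. Therefore $\|\Theta_0\|$, which is $0$, is the largest degree of a coefficient in this combination. Reducing term by term, we find that $\overline{\beta\Theta}=\overline{\Theta_0}$ is a $\overline k$--linear combination of the $u^j$ with $j\geq0$ and the $(u-w)^{-j}$ with $j\geq2$. In characteristic $0$, each of these is a derivative.
\end{proof}

\subsection{Poles of a derivative}

\begin{lemma}\label{L:primitive}
Let $V\in\overline k(u)$ be nonconstant, and assume that $F:=V'$ vanishes to order $n+1\geq2$ at $u=\infty$. Then
$$\sum_{w\in\overline k}(-1-\ord_wF)^+\geq n.$$
\end{lemma}

\begin{proof}
Since the characteristic is $0$ and $F$ vanishes at $\infty$, the function $V$ has no pole at $\infty$, and $V-V(\infty)$ vanishes there to order exactly $n$. So $V$ has at least $n$ poles in $\overline k$, counted with multiplicity. A pole of $V$ of order $j$ is a pole of $F$ of order $j+1$. The inequality follows.
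\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} M. Baker, \emph{A finiteness theorem for canonical heights attached to rational maps over function fields}, J. Reine Angew. Math. \textbf{626} (2009), 205--233.

\bibitem{BR} M. Baker and R. Rumely, \emph{Potential theory and dynamics on the Berkovich projective line}, Math. Surveys Monogr., vol. 159, Amer. Math. Soc., 2010.

\bibitem{Be} R. L. Benedetto, \emph{Heights and preperiodic points of polynomials over function fields}, Int. Math. Res. Not. (2005), no. 62, 3855--3866.

\bibitem{CS} G. S. Call and J. H. Silverman, \emph{Canonical heights on varieties with morphisms}, Compositio Math. \textbf{89} (1993), 163--205.

\bibitem{De} L. Denis, \emph{Hauteurs canoniques et modules de Drinfeld}, Math. Ann. \textbf{294} (1992), 213--223.

\bibitem{Di} V. Dimitrov, \emph{A proof of the Schinzel--Zassenhaus conjecture on polynomials}, arXiv:1912.12545.

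\bibitem{Do} E. Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. \textbf{34} (1979), 391--401.

\bibitem{HS1} P. Habegger and H. Schmidt, \emph{Lower bounds for the canonical height of a unicritical polynomial and capacity}, Forum Math. Sigma \textbf{12} (2024), doi:10.1017/fms.2023.112.

\bibitem{HS2} P. Habegger and H. Schmidt, \emph{Dynamical canonical heights and finite trees}, arXiv:2608.00774.

\bibitem{HiSi} M. Hindry and J. H. Silverman, \emph{On Lehmer's conjecture for elliptic curves}, S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Progr. Math., vol. 91, Birkh\"auser, 1990, 103--116.

\bibitem{JL} R. Jones and A. Levy, \emph{Eventually stable rational functions}, Int. J. Number Theory \textbf{13} (2017), 2299--2318.

\bibitem{Le} D. H. Lehmer, \emph{Factorization of certain cyclotomic functions}, Ann. of Math. (2) \textbf{34} (1933), 461--479.

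\bibitem{Me} J. Mello, \emph{Dobrowolski-type lower bounds for canonical heights of polynomials of Frobenius type}, arXiv:2611.32713.

\bibitem{Si} J. H. Silverman, \emph{The arithmetic of dynamical systems}, Grad. Texts in Math., vol. 241, Springer, 2007.

\bibitem{Sm} C. J. Smyth, \emph{On the product of the conjugates outside the unit circle of an algebraic integer}, Bull. London Math. Soc. \textbf{3} (1971), 169--175.

\bibitem{Te} M. Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, Nonarchimedean and tropical geometry, Simons Symp., Springer, 2016, 195--285.

\bibitem{TT} M. Temkin and I. Tyomkin, \emph{Reduction and lifting problem for differential forms on Berkovich curves}, Adv. Math. \textbf{397} (2022).

\end{thebibliography}

\end{document}
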